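\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{A proof of the Lieb--Wu solution for the ground state of the Hubbard chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Hubbard model on a ring with repulsion $U>0$. We prove that a real, ordered solution of the Lieb--Wu equations with consecutive quantum numbers gives the ground state energy, that this solution is unique on large rings, and that it converges to the solution of the Lieb--Wu integral equations at every density and magnetization. The equations are treated as conditions on sums of translates: once the spin variables are eliminated, the Jacobian is governed by a matrix with dominant diagonal, and properness makes local invertibility global. As an application we obtain the 1968 formula for the energy at half filling and the absence of a Mott transition.
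\end{abstract}
\maketitle

\section{Introduction}

This paper proves that the Bethe ansatz of Lieb and Wu \cite{LW68} gives the ground state energy of the \emph{Hubbard Hamiltonian}
\[
H=-\sum_{x=1}^L\sum_{b=\up,\dn}\bigl(c^*_{x,b}c_{x+1,b}+c^*_{x+1,b}c_{x,b}\bigr)+U\sum_{x=1}^L n_{x,\up}n_{x,\dn}
\]
on a ring of $L$ sites. Here $c_{x,b}$ are fermion operators, $n_{x,b}=c^*_{x,b}c_{x,b}$ and $U>0$. The best known special case reads as follows, with $\mathsf J_0,\mathsf J_1$ denoting Bessel functions.

\begin{theorem}\label{thm:intro}
Let $U>0$, and let $e(n)$ be the limit of the lowest $N$-particle energy divided by $L$, as $L\to\infty$ and $N/L\to n\in(0,2)$. Then
\[
e(1)=-4\int_0^\infty\frac{\mathsf J_0(\omega)\mathsf J_1(\omega)}{\omega(1+e^{U\omega/2})}\,d\omega ,
\]
and the one-sided derivatives of $e$ at $n=1$ satisfy
\[
e'(1+)-e'(1-)=U-4+8\int_0^\infty\frac{\mathsf J_1(\omega)}{\omega(1+e^{U\omega/2})}\,d\omega>0 .
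\]
\end{theorem}

The general results are Theorems \ref{thm:finite} and \ref{thm:limit}. First we recall why these familiar formulae need a proof.

\medskip
The Bethe ansatz turns each solution of a nonlinear system into a vector $\psi$ with $H\psi=E\psi$. It does not tell us that $\psi\ne0$, nor which solution belongs to the ground state, nor how the solutions behave as $L\to\infty$. Lieb and Wu returned to these points in \cite{LW03}. They analysed the limiting integral equations rigorously, and pointed out that the passage from $H$ to these equations rests on assumptions.

The closest earlier work is that of Goldbaum \cite{G}. He proved that real, ordered solutions exist, that there is a connected family of them reaching $U=\infty$, and that they have the expected limit for the absolute ground state at half filling. To conclude that they describe the ground state, his argument needs $\psi\neq0$ all along the family. This was left open; a formula for $\|\psi\|$ had been conjectured by G\"ohmann and Korepin \cite{GK}. As far as we know, the identification of the ground state, the uniqueness of the solution and its limit at general densities have not been established since.

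More is known for the XXZ chain, which has only one kind of roots. Yang and Yang \cite{YY} identified its ground state, and Kozlowski \cite{Ko} proved uniqueness and condensation of the roots on long chains. Duminil-Copin, Kozlowski, Krachun, Manolescu and Tikhonovskaia \cite{DC} identified the leading eigenvalue of the six-vertex model by analytic continuation in the anisotropy. We borrow the idea that analyticity can replace nonvanishing from this line of work.

\medskip
Our plan comes from a different subject. Farkas, Nagy and R\'ev\'esz \cite{FNR} study functions $J(x)+\sum_jK_j(x-y_j)$, called sums of translates, and show that the ordered nodes $y_j$ are determined by the differences of consecutive interval maxima. Their Jacobian has off-diagonal entries of one sign and column sums bounded away from zero, so it is invertible. Their map is also proper, and hence it is a global homeomorphism.

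The Lieb--Wu equations likewise prescribe the increments of sums of translates between consecutive nodes, but their Jacobian does not have this sign pattern. Our main observation is that the pattern appears after the spin variables have been eliminated (Lemma \ref{lem:sign}). In \cite{FNR} the signs come from concavity of the kernels. Here they come from the monotonicity of a two-body scattering phase. Momenta with $\cos k<0$ have no counterpart in \cite{FNR}, and we control them by a maximum principle in Section \ref{sec:pos}.

\section{Setting and preliminaries}

Let $E(L,N,M)$ be the lowest eigenvalue of $H$ for $N$ particles, $M$ of which have spin down. We call $(L,N,M)$ \emph{admissible} if $L\ge3$, $N$ is even, $M$ is odd and $2M\le N\le L$.

For such a triple take the basis in which the up spins are created first and the down spins next, each in increasing order of sites. Since $M$ and $N-M$ are odd, $H$ is irreducible with non-positive off-diagonal entries. By the Perron--Frobenius theorem the ground state is simple and has positive coordinates. In particular, $E(L,N,M)$ is a real analytic function of $U$.

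Put $\theta(x):=2\arctan x$, $t:=4/U$, $I_j:=j-\frac{N+1}2$ and $J_\alpha:=\alpha-\frac{M+1}2$. The \emph{Lieb--Wu equations} for $k\in\RR^N$ and $\lambda\in\RR^M$ are
\begin{align}
Lk_j+\sum_{\alpha=1}^M\theta(s_j-\lambda_\alpha)&=2\pi I_j\qquad(j=1,\dots,N),\tag{C}\label{C}\\
\sum_{j=1}^N\theta(\lambda_\alpha-s_j)-\sum_{\beta=1}^M\theta\Bigl(\frac{\lambda_\alpha-\lambda_\beta}2\Bigr)&=2\pi J_\alpha\qquad(\alpha=1,\dots,M),\tag{S}\label{S}
\end{align}
where $s_j=t\sin k_j$. They make sense also for $t=0$. A solution is \emph{ordered} if $k$ belongs to
\[
K:=\{k\in\RR^N: k_1<\dots<k_N<k_1+2\pi\}.
\]

\begin{theorem}\label{thm:finite}
Let $(L,N,M)$ be admissible.
\begin{itemize}
\item[(a)] For every $U>0$ there is an ordered solution with
\[
E(L,N,M)=-2\sum_{j=1}^N\cos k_j .
\]
Except for finitely many $U$, its Bethe vector \eqref{eq:psi} is a non-zero multiple of the ground state.
\item[(b)] The ordered solution is unique, and analytic in $U$, for $U>4$. For each $U_0>0$ there is an $L_0$, depending only on $U_0$, such that the same holds for all $U\ge U_0$ if $L\ge L_0$.
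\end{itemize}
\end{theorem}

Write $u:=U/4$ and $a_r(x):=ru/\bigl(\pi(x^2+r^2u^2)\bigr)$. The \emph{Lieb--Wu integral equations} are
\begin{equation}\label{eq:int}
\begin{aligned}
\rho(k)&=\frac1{2\pi}+\cos k\int_{-B}^Ba_1(\sin k-y)\sigma(y)\,dy,\\
\sigma(x)&=\int_{-Q}^Qa_1(x-\sin k)\rho(k)\,dk-\int_{-B}^Ba_2(x-y)\sigma(y)\,dy .
\end{aligned}
\end{equation}
By a solution we mean $0<Q\le\pi$, $0\le B\le\infty$ and even functions $\rho,\sigma$ satisfying \eqref{eq:int}, which are non-negative and integrable on $[-Q,Q]$ and $(-B,B)$, respectively.

\begin{theorem}\label{thm:limit}
Let $U>0$, $0<n\le1$ and $0\le m\le n/2$. There is exactly one solution of \eqref{eq:int} with $\int_{-Q}^Q\rho=n$ and $\int_{-B}^B\sigma=m$. If $L\to\infty$, $N/L\to n$ and $M/L\to m$, with arbitrary parities, then
\[
\frac{E(L,N,M)}L\to-2\int_{-Q}^Q\rho(k)\cos k\,dk .
\]
\end{theorem}

The remaining densities reduce to these by the spin flip and the particle--hole transformation.

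\medskip
We now state the classical results that we use. Let $P_{jl}$ exchange the factors $j$ and $l$ of $\CC^2\otimes(\CC^2)^{\otimes N}$, the first factor having index $0$. For an arbitrary $s\in\RR^N$ set $\mathcal L_j(x):=x-s_j-i+2iP_{0j}$, and write, as a matrix in the factor $0$,
\[
\mathcal L_N(x)\cdots\mathcal L_1(x)=\begin{pmatrix}\mathcal A(x)&\mathcal B(x)\\ \mathcal C(x)&\mathcal D(x)\end{pmatrix}.
\]
Define $\Omega=\Omega(s,\lambda):=\mathcal B(\lambda_1)\cdots\mathcal B(\lambda_M)|{\up\cdots\up}\rangle$. With $W(x):=\prod_j(x-s_j)$ and $Y(x):=\prod_\alpha(x-\lambda_\alpha)$, define the rational function $\tau$ by
\begin{equation}\label{eq:TQ}
\tau(x)Y(x)=W(x+i)Y(x-2i)+W(x-i)Y(x+2i).
\end{equation}
Let $G$ be the Jacobian of the left side of \eqref{S} with respect to $\lambda$. It is a symmetric matrix. Suppose that $\lambda\in\RR^M$ solves \eqref{S}. The $\lambda_\alpha$ are then distinct, because the $J_\alpha$ are.

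\begin{itemize}
\item[(B1)] (See \cite{KBI}.) We have $(\mathcal A(x)+\mathcal D(x))\Omega=\tau(x)\Omega$. For $s=0$ also $H_0\Omega=-\sum_\alpha\frac4{1+\lambda_\alpha^2}\,\Omega$, where $H_0:=\sum_{j=1}^N(P_{j,j+1}-1)$ is the Heisenberg ring.
\item[(B2)] (Slavnov \cite{Sl}, see also \cite{KMT}.) For generic $x_1,\dots,x_M\in\CC$ the number $\langle{\up\cdots\up}|\mathcal C(x_1)\cdots\mathcal C(x_M)\Omega$ is a non-zero multiple of $\det\bigl[\partial\tau(x_\beta)/\partial\lambda_\alpha\bigr]$.
\item[(B3)] (Gaudin and Korepin, see \cite{Kor,KMT}.)
\[
\|\Omega\|^2=2^M\prod_\alpha|W(\lambda_\alpha+i)|^2\prod_{\alpha<\beta}\Bigl(1+\frac4{(\lambda_\alpha-\lambda_\beta)^2}\Bigr)\det G .
\]
\item[(B4)] (Yang and Yang \cite{YY}.) For $s=0$ there is a real solution of \eqref{S} for which $-\sum_\alpha4/(1+\lambda_\alpha^2)$ is the lowest eigenvalue of $H_0$ with $M$ down spins.
\item[(B5)] (Lieb and Wu \cite{LW68}, see \cite[Ch.~3]{book}.) Let $(k,\lambda)$ be an ordered solution of \eqref{C}, \eqref{S} with $t>0$. For sites $x_j$, spins $b_j$ and a permutation $q$ with $1\le x_{q1}\le\dots\le x_{qN}\le L$ put
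\begin{equation}\label{eq:psi}
\psi(x,b):=\sgn q\sum_{p\in S_N}\sgn p\;\Omega\bigl((s_{p1},\dots,s_{pN}),\lambda\bigr)_{b_{q1}\dots b_{qN}}\,e^{i\sum_jk_{pj}x_{qj}} .
\end{equation}
This defines an antisymmetric wave function, possibly zero, which satisfies $H\psi=-2\bigl(\sum_j\cos k_j\bigr)\psi$.
\end{itemize}

\section{Elimination of the spin variables}

In this section $s\in\RR^N$ is a free parameter. Much more general nonvanishing results than the next one are known for the Heisenberg chain, cf.\ \cite{MTV}. We include the short proof of the case we need.

\begin{lemma}\label{lem:det}
At every real solution of \eqref{S} we have $\Omega\ne0$ and $\det G>0$.
\end{lemma}
\begin{proof}
By (B2) and (B3) it suffices to show that the functions $\partial\tau/\partial\lambda_\alpha$ of $x$ are linearly independent. Suppose that $\sum c_\alpha\,\partial\tau/\partial\lambda_\alpha\equiv0$, and let $Z:=\sum c_\alpha\,\partial Y/\partial\lambda_\alpha$, a polynomial of degree less than $M$. Differentiating \eqref{eq:TQ} we see that $Z$ satisfies \eqref{eq:TQ} in place of $Y$. Elimination of $\tau$ shows that
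\[
V(x):=Y(x+i)Z(x-i)-Y(x-i)Z(x+i)
\]
satisfies $V(x+i)W(x-i)=V(x-i)W(x+i)$. Thus $V/W$ is a periodic rational function, hence a constant. Since $\deg V<2M\le N$, we get $V=0$. Then $Z/Y$ is periodic too, so $Z=0$. As the $\lambda_\alpha$ are distinct, all $c_\alpha$ vanish.
\end{proof}

For $0\le\varepsilon\le1$ let (S$_\varepsilon$) denote \eqref{S} with the sum over $\beta$ multiplied by $\varepsilon$.

\begin{lemma}[Properness]\label{lem:proper}
The real solutions of {\rm(S$_\varepsilon$)}, $0\le\varepsilon\le1$, stay bounded while $s$ stays bounded.
\end{lemma}
\begin{proof}
Otherwise, by symmetry and after passing to a subsequence, $r\ge1$ of the $\lambda_\alpha$ tend to $+\infty$. Add the corresponding $r$ equations. The terms involving two of these roots cancel, so the lower limit of the left side is at least $\pi rN-\pi r(M-r)$. The right side is at most $\pi r(M-r)$. Hence $N\le2(M-r)$, a contradiction.
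\end{proof}

\begin{proposition}\label{prop:spin}
For each $s\in\RR^N$ the system \eqref{S} has exactly one real solution $\lambda(s)$. It is analytic in $s$, it satisfies $\lambda_1<\dots<\lambda_M$, and $G$ is positive definite there.
\end{proposition}
\begin{proof}
No solution of (S$_\varepsilon$) has two equal coordinates. By Lemma \ref{lem:proper} the Brouwer degree of the system in each of the $M!$ chambers of $\RR^M$ is therefore independent of $\varepsilon$. For $\varepsilon=0$ the equations decouple. They have one solution, which is increasing in $\alpha$ and has positive Jacobian. So the degree is $1$ in the increasing chamber and $0$ in the others. For $\varepsilon=1$ each solution contributes $+1$, by Lemma \ref{lem:det}. This gives existence, uniqueness and the ordering, and the implicit function theorem gives analyticity.

Since $\det G$ never vanishes, it is enough to check positive definiteness for one $s$. Put $s_{2\alpha-1}=s_{2\alpha}=\alpha r$ for $\alpha\le M$. Put half of the other $s_j$ at $0$ and half at $(M+1)r$. In the variables $y_\alpha=\lambda_\alpha-\alpha r$ the equations \eqref{S} converge in $C^1_{\rm loc}$, as $r\to\infty$, to $2\theta(y_\alpha)=0$. Hence for large $r$ the solution is near $y=0$, and $G$ is near $4$ times the identity.
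\end{proof}

\section{The dominant diagonal and the homeomorphism property}

Define
\[
\varphi_j(s):=\sum_\alpha\theta\bigl(s_j-\lambda_\alpha(s)\bigr),\qquad D_j:=\sum_\alpha\theta'\bigl(s_j-\lambda_\alpha(s)\bigr),\qquad S:=\Bigl[\frac{\partial\varphi_j}{\partial s_l}\Bigr].
\]
The Lieb--Wu equations are now equivalent to
\begin{equation}\label{eq:red}
Lk+\varphi(t\sin k)=2\pi I .
\end{equation}
Summation of \eqref{S} gives $\sum_j\varphi_j=0$, so every solution has $\sum_jk_j=0$.

\begin{lemma}\label{lem:sign}
The matrix $S$ is symmetric, its off-diagonal entries are non-positive, and its rows sum to zero. As quadratic forms,
\[
0\le S\le\diag(D_j).
\]
\end{lemma}
\begin{proof}
Let $A:=[\theta'(s_j-\lambda_\alpha)]$. Differentiation of \eqref{S} yields $\partial\lambda/\partial s=G^{-1}A^T$, whence
\[
S=\diag(D_j)-AG^{-1}A^T .
\]
Symmetry and the upper bound follow from Proposition \ref{prop:spin}. The rows sum to zero because a common translation of the $s_j$ translates all $\lambda_\alpha$ by the same amount.

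To find the signs, evaluate (B1) at $x=s_j+i$, where $\mathcal L_j=2iP_{0j}$ and $W(x-i)=0$. After division by $W(s_j+2i)$ we obtain
\[
T_j\Omega=\prod_\alpha\frac{s_j-\lambda_\alpha-i}{s_j-\lambda_\alpha+i}\,\Omega=(-1)^Me^{i\varphi_j}\Omega .
\]
Here
\[
T_j:=X_{j,j-1}\cdots X_{j,1}X_{j,N}\cdots X_{j,j+1},\qquad X_{j,l}:=\frac{s_j-s_l+2iP_{jl}}{s_j-s_l+2i}.
\]
The operator $X_{j,l}$ is unitary. It equals $1$ on the range of $1+P_{jl}$, and $-e^{i\theta((s_j-s_l)/2)}$ on the range of the projection $\frac12(1-P_{jl})$. Therefore
\[
-iX_{j,l}^{-1}\frac{\partial X_{j,l}}{\partial s_l}=-\frac{4}{4+(s_j-s_l)^2}\cdot\frac{1-P_{jl}}2\le0 .
\]
For $l\ne j$ only this factor of $T_j$ depends on $s_l$. So $-iT_j^{-1}\partial T_j/\partial s_l$ is unitarily equivalent to the last operator. Differentiate the eigenvalue equation along $\lambda=\lambda(s)$ and take the scalar product with $T_j\Omega$. The terms containing $\partial\Omega/\partial s_l$ cancel, and we are left with
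\[
\frac{\partial\varphi_j}{\partial s_l}\,\|\Omega\|^2=\Bigl\langle\Omega,-iT_j^{-1}\frac{\partial T_j}{\partial s_l}\Omega\Bigr\rangle\le0 .
\]
As $\Omega\ne0$, this proves $S_{jl}\le0$. Finally, $v^TSv=\sum_{j<l}|S_{jl}|(v_j-v_l)^2\ge0$.
\end{proof}

The Jacobian of \eqref{eq:red} is $L+tS\diag(\cos k_j)$. If all $\cos k_j\ge0$, it has non-positive off-diagonal entries and column sums $L$, exactly the situation of \cite[Section 6]{FNR}. In general we impose the condition
\begin{equation}\tag{P}\label{P}
L+tD_j\cos k_j>0\qquad(j=1,\dots,N).
\end{equation}
Since $D_j\le2M\le L$, it holds automatically for $0\le t<1$.

\begin{lemma}\label{lem:local}
If $t\ge0$ and \eqref{P} holds, then the Jacobian of \eqref{eq:red} is invertible.
\end{lemma}
\begin{proof}
Let $\delta$ be in its kernel, and put $v_j:=\delta_j\cos k_j$, so that $L\delta+tSv=0$. Split $v=v'+v''$, where $v'$ is supported on the indices with $\cos k_j\ge0$ and $v''$ on the others. Multiplying by $v'-v''$ and using Lemma \ref{lem:sign} we get
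\begin{align*}
0&=L\sum_j|\cos k_j|\delta_j^2+t\,v'^TSv'-t\,v''^TSv''\\
&\ge\sum_{\cos k_j\ge0}L\cos k_j\,\delta_j^2+\sum_{\cos k_j<0}|\cos k_j|\,(L+tD_j\cos k_j)\,\delta_j^2 .
\end{align*}
Hence $v=0$, and then $\delta=0$.
\end{proof}

\begin{proposition}\label{prop:homeo}
Let $\Sigma$ be the set of pairs $(t,k)\in[0,t_1]\times K$ satisfying \eqref{eq:red}. Then $\Sigma$ is compact. If \eqref{P} holds on $\Sigma$, then the projection $\Sigma\to[0,t_1]$ is a homeomorphism with analytic inverse.
\end{proposition}
\begin{proof}
The set $\Sigma$ is bounded, because $\sum k_j=0$. There is no solution on $\partial K$: by \eqref{C}, $k_j=k_{j+1}$ would give $I_j=I_{j+1}$, and $k_N=k_1+2\pi$ would give $L=N-1$. Thus $\Sigma$ is compact.

Under \eqref{P} the projection is a local homeomorphism with analytic local inverses, by Lemma \ref{lem:local}. Being proper, it is a covering map, cf.\ \cite{Ho}. At $t=0$ all $\varphi_j$ are equal, hence zero, and the only solution is $k=2\pi I/L\in K$. So the covering has one sheet.
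\end{proof}

This proves Theorem \ref{thm:finite}(b) for $U>4$.

\section{Positivity of the densities}\label{sec:pos}

We next verify \eqref{P} on large rings. Following \cite{LW03} we use the positive kernels
\[
h(x):=\frac1{4u\cosh(\pi x/2u)},\qquad R:=h*a_1 ,
\]
both of integral $1/2$. Their Fourier transforms are
\[
\hat a_r=e^{-ru|\omega|},\qquad \hat h=\frac{\hat a_1}{1+\hat a_2},\qquad \hat R=\frac{\hat a_2}{1+\hat a_2}.
\]
Let $w(x):=1/(2\pi\sqrt{1-x^2})$ on $(-1,1)$, and $w:=0$ elsewhere. The next lemma expresses the positivity of the density at half filling, which is known from \cite{LW03}.

\begin{lemma}\label{lem:w}
We have $2R*w<w$ on $(-1,1)$.
\end{lemma}
\begin{proof}
Let $g(z):=(1-z^2)^{-1/2}$ on the plane cut along the real rays $|y|\ge1$, with $g(0)=1$. Then $(a_r*w)(x)=\frac1{2\pi}\operatorname{Re}g(x+iru)$, and $R=a_2-a_4+a_6-\cdots$. Apply the residue theorem to $g(z)/\sinh(\pi(z-x)/2u)$ and collapse the contour onto the cuts. For $|x|<1$ this gives
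\begin{align*}
w(x)-2(R*w)(x)&=\frac1{2\pi}\sum_{r\in\mathbb Z}(-1)^rg(x+2iru)\\
&=\frac1{4\pi u}\int_{|y|>1}\frac{dy}{\sqrt{y^2-1}\,|\sinh(\pi(y-x)/2u)|}>0 .\qedhere
\end{align*}
\end{proof}

For finite non-negative measures $\nu$ on $\RR/2\pi\mathbb Z$ and $\mu$ on $\RR$, let $\nu_*$ be the image of $\nu$ under $\sin$, and set
\begin{equation}\label{eq:dens}
f:=a_1*\mu,\qquad\rho(k):=\frac1{2\pi}+f(\sin k)\cos k,\qquad\sigma:=a_1*\nu_*-a_2*\mu .
\end{equation}
Subscripts $\pm$ denote positive and negative parts. Nothing is assumed about the supports in the following maximum principle.

\begin{lemma}\label{lem:max}
Suppose that $\nu\le\rho_+\,dk$ and $\mu\le\sigma_+\,dx$. Then $\sigma\ge h*\nu_*$ on $\RR$, and $\rho\ge c$ everywhere, where $c>0$ depends only on $u$.
\end{lemma}
\begin{proof}
Taking Fourier transforms in \eqref{eq:dens} we find
\begin{equation}\label{eq:holes}
\sigma=h*\nu_*+R*(\sigma-\mu),\qquad f=R*\nu_*-h*(\sigma-\mu).
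\end{equation}
Since $\sigma-\mu\ge-\sigma_-$, the first identity yields $\sigma_-\le R*\sigma_-$. Integration gives $\|\sigma_-\|_1\le\frac12\|\sigma_-\|_1$, so $\sigma_-=0$. Thus $\sigma-\mu\ge0$, whence $\sigma\ge h*\nu_*$ and $f\le R*\nu_*$.

Each $x\in(-1,1)$ has two preimages under $\sin$, with opposite cosines. Therefore $\nu_*$ has a density not exceeding
\[
(w+f)+(w-f)_+=2w+\chi,
\]
where $\chi:=(f-w)_+$ on $(-1,1)$ and $\chi:=0$ elsewhere. It follows that $f\le2R*w+R*\chi$. By Lemma \ref{lem:w} we get $\chi\le R*\chi$, so $\chi=0$ as before. Consequently
\[
\rho(k)\ge\frac1{2\pi}-2|\cos k|\,(R*w)(\sin k).
\]
The right side is continuous, and it is positive by Lemma \ref{lem:w}.
\end{proof}

To an ordered solution with $t>0$ we attach the points $\Lambda_\alpha:=u\lambda_\alpha$, the measures
\[
\nu_L:=\frac1L\sum_j\delta_{k_j},\qquad\mu_L:=\frac1L\sum_\alpha\delta_{\Lambda_\alpha},
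\]
and the functions $\rho_L,\sigma_L$ given by \eqref{eq:dens}. The left side of \eqref{P} equals $2\pi L\rho_L(k_j)$. Subtracting two equations of \eqref{C}, or two of \eqref{S}, we obtain
\begin{equation}\label{eq:count}
L\int_{k_j}^{k_l}\rho_L=l-j,\qquad L\int_{\Lambda_\alpha}^{\Lambda_\beta}\sigma_L=\beta-\alpha .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:finite}(b)]
By Proposition \ref{prop:homeo} it suffices to show that, for large $L$, condition \eqref{P} holds at all ordered solutions with $U_0/4\le u\le1$. If not, take violating solutions with $L\to\infty$. We may assume that $u$ converges, $\nu_L\to\nu$ weakly and $\mu_L\to\mu$ vaguely. Then $\rho_L\to\rho$ uniformly and $\sigma_L\to\sigma$ locally uniformly, with $\rho,\sigma$ as in \eqref{eq:dens}.

Both families of roots are ordered. So by \eqref{eq:count} an interval contains at most $1+L\int(\sigma_L)_+$ of the $\Lambda_\alpha$, and an arc contains at most $2+L\int(\rho_L)_+$ of the $k_j$, the integrals being taken over the interval and the arc. In the limit we obtain the hypotheses of Lemma \ref{lem:max}. Hence $\rho\ge c>0$, and $\rho_L>0$ for large $L$, a contradiction.
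\end{proof}

\section{Identification of the ground state}

Fix an admissible triple. For $0\le t<1$ let $k(t)$ be the unique ordered solution, and let $\psi_t$ be the vector \eqref{eq:psi}. It is continuous also at $t=0$. The following argument at strong coupling goes back to \cite{LW03,G}.

\begin{lemma}\label{lem:large}
For all small $t>0$ the vector $\psi_t$ is a non-zero multiple of the ground state.
\end{lemma}
\begin{proof}
By (B1), (B4), Lemma \ref{lem:det} and the uniqueness in Proposition \ref{prop:spin}, the vector $\Omega(0,\lambda(0))$ is a ground state of $H_0$. As $N$ is even, the Perron--Frobenius theorem shows that, up to a common phase, its coordinate with down spins at $y_1<\dots<y_M$ is $(-1)^{\sum y_\alpha}$ times a positive number.

At $t=0$ the sum over $p$ in \eqref{eq:psi} factors out as
\[
\det\bigl[e^{2\pi iI_jx_{ql}/L}\bigr]=\text{const}\cdot\prod_{j<l}\sin\frac{\pi(x_{ql}-x_{qj})}L,\qquad\text{const}\neq0 .
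\]
In the basis of Section 2, the sorting permutation has $\sgn q=\pm(-1)^{\sum y_\alpha}$ with a fixed sign $\pm$. Therefore, up to a phase, $\psi_0$ is positive on all configurations without doubly occupied sites, and zero on the others.

Let $\Psi_t$ be the normalized positive ground state. Since $N\le L$, its energy is at most $0$, so $U\sum_x\langle\Psi_t,n_{x,\up}n_{x,\dn}\Psi_t\rangle\le2N$. Every limit point of $\Psi_t$ as $t\to0$ is thus a non-negative unit vector without double occupancy, and is not orthogonal to $\psi_0$. So $\langle\psi_t,\Psi_t\rangle\ne0$ for small $t$. By (B5) the two vectors have the same eigenvalue, and this eigenvalue is simple.
\end{proof}

Where \eqref{P} is available, Proposition \ref{prop:homeo} and analyticity in $U$ already extend the energy formula from small $t$. To reach all $U$ on a small ring we follow the curve of solutions through its possible singular points, as in analytic global bifurcation theory \cite{BT}.

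\begin{proof}[Proof of Theorem \ref{thm:finite}(a)]
Take the sine of the difference of the two sides in each of \eqref{C} and \eqref{S}, and clear the positive denominators. Together with $\cos^2k_j+\sin^2k_j=1$ this gives $2N+M$ real polynomial equations in the $2N+M+1$ variables $(t,\cos k,\sin k,\lambda)$.

By Lemmas \ref{lem:det} and \ref{lem:local}, the solutions with $0\le t<1$ are smooth points of dimension one of the complex variety so defined. They therefore lie on one irreducible curve $\Gamma$, defined over $\RR$. The real points of the normalization of $\Gamma$ form a real analytic one-dimensional manifold. Its map to $\RR^{2N+M+1}$ is analytic and proper, and it is one-to-one over the smooth points of $\Gamma$.

Start at the point with $t=0$, and run along its connected component, initially in the direction of increasing $t$. Lift the $k_j$ continuously. The left sides of \eqref{C} and \eqref{S} are continuous and take values in $\pi\mathbb Z$, so they are constant. There are no solutions on $\partial K$. Hence the path consists of ordered solutions.

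After passing $t=1/2$ the path never returns to this value. Indeed, by uniqueness the first return would be to the same point of the manifold. The component would be a circle, and the path would arrive with $t$ increasing, which is impossible at a first return from $t>1/2$. So the component is a line, and the path leaves every compact set. As $k$ is bounded and $\lambda=\lambda(t\sin k)$, we must have $t\to\infty$. Thus every $t>0$ is attained.

Along the path, $E(L,N,M)+2\sum\cos k_j$ is real analytic for $t>0$. It vanishes initially by Lemma \ref{lem:large}, hence identically. By (B5), $\psi$ is then a multiple of the ground state. Its coordinates are polynomials on $\Gamma$, not all identically zero, so $\psi$ vanishes at only finitely many points.
\end{proof}

\section{The thermodynamic limit}

\begin{lemma}\label{lem:uniq}
The system \eqref{eq:int} has at most one solution with given $n$ and $m$.
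\end{lemma}
\begin{proof}
For a solution let $\nu:=\rho\,dk$ on $[-Q,Q]$ and $\mu:=\sigma\,dx$ on $(-B,B)$. By Lemma \ref{lem:max}, $\rho$ and $\sigma$ are positive everywhere. Let $\mathcal N,\mathcal M,F,z$ be the odd primitives of $\nu_*,\mu,f,\sigma$. Then
\[
F=a_1*\mathcal M,\qquad z=a_1*\mathcal N-a_2*\mathcal M,\qquad\mathcal M=\max\bigl(-\tfrac m2,\min(z,\tfrac m2)\bigr).
\]
The odd primitive of $\rho$ is the increasing function $k/2\pi+F(\sin k)$. So for $0\le x\le1$,
\[
\mathcal N(x)=\min\Bigl(\frac{\arcsin x}{2\pi}+F(x),\frac n2\Bigr)+\Bigl(\frac{n-1}2+\frac{\arcsin x}{2\pi}-F(x)\Bigr)_+ ,
\]
while $\mathcal N(x)=n/2$ for $x\ge1$. Both terms are $1$-Lipschitz in $F(x)$. The first is non-decreasing in it and the second is non-increasing.

Let $\Delta$ denote the difference between two solutions. The formulae above give $|\Delta\mathcal N|\le|\Delta F|$ and $(\Delta\mathcal M)^2\le\Delta\mathcal M\,\Delta z$ pointwise. Also $\Delta\mathcal M\in L^2(\RR)$, because $0<\sigma\le a_1*\nu_*=O(x^{-2})$. Using $a_2=a_1*a_1$ we conclude that
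\[
\|\Delta\mathcal M\|_2^2\le\langle\Delta\mathcal M,\Delta z\rangle=\langle\Delta F,\Delta\mathcal N\rangle-\|\Delta F\|_2^2\le0 .
\]
Hence $\mu$, $\rho$, $Q$, $\sigma$ and $B$ agree in turn.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Adding or removing one particle changes the lowest energy by at most $2+U$. This follows by using $c^*_{x,b}\Psi$ and $c_{x,b}\Psi$ as trial vectors, where $\Psi$ is a ground state, and summing over $x$. So we may assume that the triples are admissible.

For large $L$ the ordered solution is unique, hence invariant under the reflection $(k_j,\Lambda_\alpha)\mapsto(-k_{N+1-j},-\Lambda_{M+1-\alpha})$. In particular $|k_j|<\pi$, and \eqref{C}, \eqref{S} become
\begin{equation}\label{eq:count2}
\int_0^{k_j}\rho_L=\frac{I_j}L,\qquad\int_0^{\Lambda_\alpha}\sigma_L=\frac{J_\alpha}L .
\end{equation}
If $\Lambda_\alpha\ge x>1$, then \eqref{eq:count} gives
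\[
\frac{M-\alpha}L\le\int_x^\infty a_1*(\nu_L)_*\le\frac u{\pi(x-1)}.
\]
So the measures $\mu_L$ are tight.

Pass to a subsequence along which $\nu_L\to\nu$ and $\mu_L\to\mu$ weakly. Then $\rho_L\to\rho$ uniformly and $\sigma_L\to\sigma$ in $L^1(\RR)$. As in Section \ref{sec:pos}, Lemma \ref{lem:max} applies, so $\rho>0$ and $\sigma>0$. The function $z(x):=\int_0^x\sigma$ is strictly increasing, and by \eqref{eq:count2} we have $z(\Lambda_\alpha)=J_\alpha/L+o(1)$ uniformly in $\alpha$. Counting the roots we find
\[
\mu([0,x])=\min\bigl(z(x),m/2\bigr)\qquad(x\ge0).
\]
Since $z(\infty)=(n-m)/2\ge m/2$, there is a $B\in[0,\infty]$ with $z(B)=m/2$, and $\mu$ is the restriction of $\sigma\,dx$ to $(-B,B)$. In the same way $\nu$ is the restriction of $\rho\,dk$ to $[-Q,Q]$, where $\int_0^Q\rho=n/2\le1/2=\int_0^\pi\rho$.

We have obtained a solution of \eqref{eq:int} with the prescribed $n$ and $m$. By Lemma \ref{lem:uniq} it does not depend on the subsequence. Finally, $E(L,N,M)/L=-2\int\cos k\,d\nu_L$ by Theorem \ref{thm:finite}, and the assertion follows.
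\end{proof}

\section{Application to the half-filled band}

What remains is the computation of Lieb and Wu, which we include for completeness.

\begin{proof}[Proof of Theorem \ref{thm:intro}]
By spin symmetry the lowest $N$-particle energy is attained at $M=\lfloor N/2\rfloor$. So for $n\le1$ we apply Theorem \ref{thm:limit} with $m=n/2$. Then $B=\infty$ and $\mu=\sigma\,dx$, and \eqref{eq:holes} gives $f=R*\nu_*$.

Let $\eta$ be the restriction of $\rho\,dk$ to $Q<|k|\le\pi$. It has mass $1-n$. The image of $\rho\,dk$ under $\sin$ is $2w\,dx$, so $f=2R*w-R*\eta_*$. Therefore
\begin{align*}
e(n)={}&-4\int_{-\pi}^\pi(R*w)(\sin k)\cos^2k\,dk\\
&+2\int\Bigl(\cos k'+\int_{-\pi}^\pi R(\sin k-\sin k')\cos^2k\,dk\Bigr)d\eta(k').
\end{align*}
The first term is $e(1)$. Inserting
\[
\hat R=\frac1{1+e^{U|\omega|/2}},\qquad 2\hat w=\mathsf J_0,\qquad\int_{-\pi}^\pi\cos(\omega\sin k)\cos^2k\,dk=\frac{2\pi\mathsf J_1(\omega)}\omega
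\]
we get its stated value. As $n\uparrow1$ we have $Q\to\pi$, because $\rho\ge c$. Hence
\[
e'(1-)=2-2\int_{-\pi}^\pi R(\sin k)\cos^2k\,dk=2-4\int_0^\infty\frac{\mathsf J_1(\omega)}{\omega(1+e^{U\omega/2})}\,d\omega .
\]
The particle--hole transformation gives $e(2-n)=e(n)+U(1-n)$. (For odd $L$ it also changes the sign of one bond, which does not affect the limit.) Thus $e'(1+)=U-e'(1-)$, and the formula for the jump follows. By a known identity \cite{Ov} the jump equals
\[
\frac{16}U\int_1^\infty\frac{\sqrt{y^2-1}}{\sinh(2\pi y/U)}\,dy ,
\]
which is positive.
\end{proof}

\begin{remark}
Two questions about finite rings are not settled here, and neither affects the energy formulae. We do not prove uniqueness of the ordered solution when $U\le4$ and $L$ is small. We also do not exclude that the unnormalized vector \eqref{eq:psi} vanishes at finitely many values of $U$. At such a value the ground state is the limit of the normalized Bethe vectors along the curve $\Gamma$.
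\end{remark}

\end{document}
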